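\documentclass[10pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{coro}[lm]{Corollary}
\newtheorem*{teoa}{Theorem A}
\newtheorem*{teob}{Theorem B}
\newtheorem*{teoc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[lm]{Definition}
\newtheorem{oss}[lm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}

\title[The sublinear Lane-Emden equation on generic domains]{On a generic planar domain, all nontrivial solutions to the sublinear Lane-Emden equation are isolated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $1<q<2$. For a generic smooth bounded domain of the plane, we show that every nontrivial solution of $-\Delta u=|u|^{q-2}u$ with zero boundary values has a smooth nodal set, is non-degenerate and is isolated. Sign, energy and Morse index are unrestricted. We deduce that the entire $q$-spectrum of the Dirichlet-Laplacian is generically discrete and simple. On the same domains, every solution of the corresponding porous medium equation, sign-changing or not, approaches a single separable solution at a power rate. The main step is a Sard-type theorem for solutions with singular zeros, at which the equation may have no linearization in the energy space.
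\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\Omega\subset\R^N$ be open and bounded, and let $1<q<2$. The critical values of the Dirichlet integral on the unit sphere of $L^q(\Omega)$ are the numbers $\lambda$ for which
\begin{equation}\label{eig}
-\Delta u=\lambda\,\|u\|_{L^q(\Omega)}^{2-q}\,|u|^{q-2}u
\end{equation}
has a nonzero solution in $H^1_0(\Omega)$. They are called \emph{$q$-eigenvalues}, and they form the \emph{$q$-spectrum} $\mathrm{Spec}(\Omega;q)$. A $q$-eigenvalue is \emph{simple} if any two of its eigenfunctions are proportional.

In the linear case $q=2$ the spectrum is always discrete, and it is simple for a generic domain, by the work of Micheletti \cite{Mi} and Uhlenbeck \cite{Uh}. Much less is known for $q<2$. The $q$-spectrum is closed, it has a least element $\lambda_1(\Omega;q)$, and it contains the diverging sequence of Lusternik-Schnirelmann values (see \cite{BF}). It is discrete on an interval, but it can fail to be discrete on disconnected sets \cite{BFex}. Brasco and Franzina \cite[Section 3.3]{BF} raised the question of its discreteness on sufficiently good sets.

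Brasco, De Philippis and Franzina \cite{BDF} answered this question at the bottom of the spectrum: $\lambda_1(\Omega;q)$ is isolated when $\Omega$ is of class $C^1$ and has finitely many components. Their argument relies on the positivity of the first eigenfunction. Several notions of second eigenvalue have been studied since then \cite{ACP,BMPTW}. To our knowledge, however, no set in dimension $N\ge2$ was known to have a discrete $q$-spectrum. We prove here that in the plane the generic domain has this property.

\subsection{The Lane-Emden equation}
Every eigenfunction of \eqref{eig} has exactly one positive multiple which solves
\begin{equation}\label{LE}
-\Delta u=|u|^{q-2}u,\qquad u\in H^1_0(\Omega).
\end{equation}
Conversely, a nontrivial solution of \eqref{LE} is an eigenfunction with eigenvalue $\lambda(u)=\|u\|_{L^q(\Omega)}^{q-2}$. The solutions of \eqref{LE} are the critical points of
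\[
\mathfrak F(u)=\frac12\int_\Omega|\nabla u|^2-\frac1q\int_\Omega|u|^q .
\]
At such points $\mathfrak F(u)=(\frac12-\frac1q)\|u\|_{L^q}^q$, so the energy and the eigenvalue determine each other.

Equation \eqref{LE} also gives the separable solutions $w=((m-1)t)^{-1/(m-1)}|u|^{q-2}u$ of the porous medium equation
\begin{equation}\label{PME}
\partial_t w=\Delta(|w|^{m-1}w)\ \text{ in }\Omega\times(0,\infty),\qquad w=0\ \text{ on }\partial\Omega\times(0,\infty),\qquad m=\frac1{q-1}.
\end{equation}
Non-negative solutions of \eqref{PME} are asymptotic to the positive separable solution \cite{AP,Va}. For data which change sign, each limit point of the rescaled orbit is a separable profile \cite{LP,Va}, and the difficulty is to show that there is only one limit point. This is known in one dimension \cite{Va} and, by a theorem of Brasco and Volzone \cite{BV}, for data of small energy. To treat all data one needs information on all the solutions of \eqref{LE}.

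\subsection{Main results}
Let $\ell\in\{3,4,\dots,\infty\}$ and let $\Omega_0\subset\R^2$ be a bounded connected open set of class $C^\ell$. We write $\Emb^\ell(\Omega_0)$ for the set of injective maps $T\in C^\ell(\overline{\Omega_0};\R^2)$ with $\det\nabla T\ne0$ everywhere. It is open in $C^\ell(\overline{\Omega_0};\R^2)$, hence a Baire space. A property holds for \emph{generic} $T$ if it holds on a countable intersection of open dense subsets.

On the sets $\Omega=T(\Omega_0)$, solutions of \eqref{LE} belong to $C^2(\overline\Omega)$. We call a solution $u$ \emph{regular} if $0$ is a regular value both of $u$ in $\Omega$ and of the normal derivative $\partial_\nu u$ on $\partial\Omega$. In this case $|u|^{q-2}\in L^p(\Omega)$ for some $p>1$ (Lemma \ref{lm:int}). We call a regular solution \emph{non-degenerate} if
\[
-\Delta\phi=(q-1)|u|^{q-2}\phi
\]
has no nonzero solution in $H^1_0(\Omega)$.

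\begin{teoa}
Let $1<q<2$. For generic $T\in\Emb^\ell(\Omega_0)$, every nontrivial solution of \eqref{LE} in $\Omega=T(\Omega_0)$ is regular and non-degenerate. In particular, it is isolated among solutions in the $L^1(\Omega)$ topology, and for each $\delta>0$ only finitely many solutions satisfy $\|u\|_{L^1(\Omega)}\ge\delta$.
\end{teoa}

The spectral counterpart is the nonlinear analogue of the Micheletti-Uhlenbeck theorem.

\begin{teob}
Let $1<q<2$. For generic $T\in\Emb^\ell(\Omega_0)$, the set $\mathrm{Spec}(T(\Omega_0);q)$ consists of a strictly increasing sequence of simple eigenvalues tending to $+\infty$.

More precisely, given $\Lambda>0$, let $\mathcal G_\Lambda$ be the set of those $T$ for which all $q$-eigenvalues in $(0,\Lambda]$ are simple, and the corresponding solutions of \eqref{LE} are regular and non-degenerate. Then $\mathcal G_\Lambda$ is open and dense.
\end{teob}

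In the next statement, \eqref{PME} is solved in the sense of the $H^{-1}$ theory of Brezis \cite{Br1,Br2}. This covers in particular all initial data in $L^r(\Omega)$ with $r>1$.

\begin{teoc}
Let $m>1$ and $q=1+1/m$, and let $\Omega$ satisfy the conclusion of Theorem A. Let $w$ solve \eqref{PME} with initial datum $w_0\in H^{-1}(\Omega)\setminus\{0\}$. Then there are a nontrivial solution $u$ of \eqref{LE} and constants $C,\tau>0$ such that
\[
\Big\|\big((m-1)t\big)^{\frac m{m-1}}\,|w(t)|^{m-1}w(t)-u\Big\|_{H^1_0(\Omega)}\le C\,t^{-\tau},\qquad\text{for } t\ge1 .
\]
\end{teoc}

\begin{oss}
We comment on the scope of these statements.
\begin{enumerate}
\item They apply to domains of any connectivity, and they produce strictly convex examples arbitrarily $C^\infty$-close to the disc. They hold simultaneously for any countable set of exponents.
\item Theorem A is false without the word ``generic'': on a disc, a non-radial solution is a limit of its own rotations.
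\item We do not treat $N\ge3$. Our proof uses that a solution has finitely many singular zeros, which is a planar fact. We also do not decide whether the Lusternik-Schnirelmann values exhaust the generic spectrum.
\end{enumerate}
\end{oss}

\subsection{Some comments on earlier genericity results}
For a $C^1$ nonlinearity, generic non-degeneracy is obtained from the Sard-Smale theorem; see Saut and Temam \cite{ST} and Henry \cite{He}. That method does not apply to \eqref{LE}. A solution can have \emph{singular zeros}, that is, points where $u=|\nabla u|=0$, and it can vanish there to the scale-invariant order
\[
\gamma=\frac2{2-q}>2 .
\]
For instance, take the positive solution in a circular sector of opening $\pi/k$ with $k>\gamma$, and extend it to the disc by odd reflections. Proposition \ref{prop:blow} gives $|u|^{q-2}\ge c\,|x|^{-2}$. Hence the second variation of $\mathfrak F$ equals $-\infty$ on every test function which does not vanish at the origin. Such solutions must be excluded before non-degeneracy even makes sense.

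Interior singular zeros were classified by Soave and Terracini \cite{SoTe}, after the unique continuation theorems of Soave and Weth \cite{SoWe} and R\"uland \cite{Ru}. The work closest to ours in method is that of Li and Wang \cite{LW}, who extended White's bumpy metrics theorem \cite{Wh} to singular minimal hypersurfaces in dimension eight. We borrow two ideas from them. One is to split the singular objects into countably many families with a fixed conical structure. The other is that, within a family, differences produce Jacobi fields of restricted growth. Their hypersurfaces are locally stable and have unique tangent cones, and they perturb the ambient metric. Here there is no stability, uniqueness of blow-ups is not used, singular points may lie on the boundary, and only a short boundary arc is moved.

\subsection{Strategy of the proof and plan of the paper}
Suppose that a solution is degenerate or is not regular. We show that the linearized equation then has a nonzero solution $G$ away from the singular zeros, with zero boundary values and at most mild poles. Near a singular zero of order $d$, we allow $G$ to grow like $r^{-\sigma}$ for a suitable $\sigma<d-1$.

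Next, we compare two solutions on nearby domains which have singular zeros of the same type. Their difference quotients converge to a function $\phi$ which decays almost like $r^{d-1}$, the rate of a translation. Thus Green's formula for $\phi$ and $G$ has no contribution from the singular zeros, and it imposes a nontrivial linear constraint on the variation of the domain. The area formula turns this constraint into a genericity statement.

Section \ref{sec:2} deals with regular solutions and Section \ref{sec:3} describes singular zeros. Section \ref{sec:4} contains the weighted estimate on which the argument rests. The Sard-type result is proved in Section \ref{sec:5}, and Theorems A, B and C in Section \ref{sec:6}. Two appendices contain the shape derivative formulas and the blow-up analysis.

\section{Regular solutions}\label{sec:2}

From now on $q\in(1,2)$ is fixed, and a \emph{domain} is a bounded connected open subset of $\R^2$ of class $C^3$. Singular zeros are taken in the closure of the domain. We pass to subsequences without relabelling. We fix $1<p<2$ with $p\,(2-q)<1$, and we set
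\[
f(s)=|s|^{q-2}s,\qquad f[s,t]=\frac{f(s)-f(t)}{s-t},\qquad f[s,s]=f'(s).
\]
By \cite[Lemma A.1]{BDF},
\begin{equation}\label{dd}
0\le f[s,t]\le 2^{2-q}|s|^{q-2},\qquad\text{for } s\ne0,\ t\in\R .
\end{equation}
We use two facts on linear equations in the plane.
\begin{itemize}
\item[(L1)] Let $A$ be uniformly elliptic and of class $C^1$, and let $V,g\in L^p$. Then $H^1$ solutions of $-\dv(A\nabla\phi)=V\phi+g$ are locally bounded and belong to $W^{2,p}_\loc$, with bounds in terms of $\sup|\phi|$, $\|V\|_{L^p}$ and $\|g\|_{L^p}$. This holds up to a $C^2$ portion of the boundary if the Dirichlet data are bounded in $W^{2,p}$ (see \cite[Chapters 8 and 9]{GT}). Thus bounded sequences of solutions subconverge locally uniformly and in $H^1_\loc$.
\item[(L2)] If $V\in L^p_\loc$, an $H^1_\loc$ solution of $-\Delta\phi=V\phi$ on a connected open set which vanishes on a disc vanishes identically \cite{Al}. Extending by zero, the same conclusion holds if $\phi=\partial_\nu\phi=0$ on a boundary arc near which $\phi\in W^{2,p}$ and $V\in L^p$.
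\end{itemize}

Let $\Omega$ be a domain and $T\in\Emb^3(\Omega)$. Composition with $T$ transforms \eqref{LE} on $T(\Omega)$ into
\begin{equation}\label{pull}
-\dv(A_T\nabla u)=J_T\,f(u),\qquad u\in H^1_0(\Omega),
\end{equation}
where $J_T=|\det\nabla T|$ and $A_T=J_T(\nabla T)^{-1}(\nabla T)^{-\top}$. We then call $(T,u)$ a \emph{pair}, and we use for $u$ the terminology introduced for $u\circ T^{-1}$. A pair with $u\not\equiv0$ is \emph{good} if $u$ is regular and non-degenerate, and \emph{bad} otherwise. Pairs carry the topology of $C^3\times C^2$.

\begin{lm}\label{lm:comp}
If $(T_j,u_j)$ are pairs and $T_j\to T$ in $\Emb^3(\Omega)$, then a subsequence converges to a pair $(T,u)$.
\end{lm}
\begin{proof}
Since $q<2$, testing \eqref{pull} with $u_j$ gives a bound in $H^1_0(\Omega)$. The global $W^{2,r}$ and Schauder estimates then give a bound in $C^{2,q-1}(\overline\Omega)$.
\end{proof}

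\begin{lm}\label{lm:int}
Let $F\subset\overline\Omega$ be compact. Assume one of the following:
\begin{itemize}
\item[(a)] $u_j\to u$ in $C^1$ near $F$, and $u$ has no singular zero in $F$;
\item[(b)] $F=\overline\Omega$, and $(T_j,u_j)\to(T,u)$ are pairs with $u$ regular.
\end{itemize}
Then, for $j$ large, $|u_j|^{q-2}$ is bounded in $L^s(F)$ for every $s<1/(2-q)$. Moreover, $f[u_j,v_j]\to f'(u)$ in $L^p(F)$ whenever $v_j\to u$ in measure. In case {\rm(b)}, $u_j$ is regular for $j$ large.
\end{lm}
\begin{proof}
Near a zero of $u$ with $\nabla u\neq0$, some directional derivative of $u_j$ is bounded away from zero. The bound follows by integrating along lines in that direction, after flattening the boundary if necessary.

In case (b) we must also consider the zeros of $\partial_\nu u$. Near such a point, in coordinates where $\Omega=\{y_2>0\}$, we have $u_j=y_2\,b_j$ with $b_j(y)=\int_0^1\partial_2u_j(y_1,ty_2)\,dt$. The functions $b_j$ converge in $C^1$, and $|\partial_1b_j|\ge c>0$ because $u$ is regular. Integrating first in $y_1$ and then in $y_2$ gives the bound. The same formula shows that $u_j$ is regular.

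The convergence of $f[u_j,v_j]$ follows from \eqref{dd} and Vitali's theorem.
\end{proof}

\begin{lm}\label{lm:stab}
Let $(T,u)$ be a good pair. There is $C>0$ such that:
\begin{itemize}
\item[(i)] every pair sufficiently close to $(T,u)$ is good;
\item[(ii)] any two such pairs satisfy $\|u_1-u_2\|_{H^1_0}\le C\,\|T_1-T_2\|_{C^1}$;
\item[(iii)] if $T=\id$, then $\|v-u\|_{H^1_0}\le C\,\|\Delta v+f(v)\|_{H^{-1}}$ for all $v\in H^1_0(\Omega)$ sufficiently close to $u$ in $L^1(\Omega)$.
\end{itemize}
\end{lm}
\begin{proof}
Let $(T_j,u_j)\to(T,u)$ and let $v_j\to u$ in measure. Multiplication by a function in $L^p$ is compact from $H^1_0$ to $H^{-1}$, with norm controlled by the $L^p$ norm. By Lemma \ref{lm:int}, the operators
\[
\mathcal L_j=-\dv(A_{T_j}\nabla\,\cdot\,)-J_{T_j}f[u_j,v_j]\colon H^1_0\to H^{-1}
\]
converge in norm to the linearized operator at $(T,u)$. The latter is injective and Fredholm of index zero. Hence the $\mathcal L_j$ have uniformly bounded inverses for $j$ large.

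Taking $v_j=u_j$ gives (i). If $(\tilde T_j,v_j)\to(T,u)$ are pairs, then
\begin{equation}\label{diff}
\mathcal L_j(u_j-v_j)=\dv\big((A_{T_j}-A_{\tilde T_j})\nabla v_j\big)+(J_{T_j}-J_{\tilde T_j})f(v_j),
\end{equation}
which gives (ii). For $(T_j,u_j)=(\id,u)$ we have $\mathcal L_j(u-v_j)=\Delta v_j+f(v_j)$, which gives (iii).
\end{proof}

\section{Singular zeros}\label{sec:3}

We treat interior and boundary points together. An \emph{interior chart} for $\Omega$ is a translation $\Phi$ of a disc $B_R$ into $\Omega$. A \emph{boundary chart} is a conformal map $\Phi$ of the half-disc $B_R\cap\{y_2\ge0\}$ onto a relatively open subset of $\overline\Omega$, which sends the diameter into $\partial\Omega$ and is of class $C^2$ with $\Phi'\neq0$. Every boundary point lies in such a chart, by the Kellogg-Warschawski theorem \cite[Theorems 3.5 and 3.6]{Po}.

In a boundary chart, functions vanishing on $\partial\Omega$ are always extended oddly in $y_2$, and $a=|\Phi'|^2$ is extended evenly. In either kind of chart, \eqref{LE} then becomes
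\begin{equation}\label{local}
-\Delta u=a\,f(u)\ \text{ in a disc},\qquad a \text{ Lipschitz},\quad \inf a>0 .
\end{equation}
Weak solutions of \eqref{local} are locally of class $C^{2,q-1}$.

The function $r^\gamma\psi(\theta)$ solves $-\Delta U=f(U)$ if and only if $\psi''+\gamma^2\psi+f(\psi)=0$. Each nonzero solution of this conservative equation is periodic and has simple zeros. It is determined up to translation by its amplitude $\mathsf a$, and its minimal period is
\[
4\int_0^1\Big(\gamma^2(1-s^2)+\tfrac2q\,\mathsf a^{q-2}(1-s^q)\Big)^{-1/2}ds .
\]
This increases strictly from $0$ to $2\pi/\gamma$ as $\mathsf a$ runs through $(0,\infty)$. So for each integer $k>\gamma$ there is one solution $\psi_k$ with minimal period $2\pi/k$, up to translation, and there are no other nonzero $2\pi$-periodic solutions. For integers $1\le k\le\gamma$ we put $\psi_k=\sin k\theta$. We define
\[
d_k=\min\{k,\gamma\},\qquad \kappa_k=\begin{cases}0,&k\le\gamma,\\ 1,&k>\gamma,\end{cases}\qquad \mathcal U_k=\big\{r^{d_k}\psi_k(\theta-\theta_0):\theta_0\in\R\big\}.
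\]
Each $U\in\mathcal U_k$ solves $-\Delta U=\kappa_kf(U)$. It has $2k$ simple zeros on the unit circle, and no singular zero except possibly the origin.

For constant $a$, the next result is essentially due to Soave and Terracini \cite{SoTe}. Boundary points force us to allow a Lipschitz weight, so we give a proof in Appendix \ref{app:B}.

\begin{prop}\label{prop:blow}
Let $u\not\equiv0$ solve \eqref{local} in a disc containing the origin, with $u(0)=0$. There are an integer $k\ge1$ and a function $h(r)=r^{d_k+o(1)}$ such that $r^2h(r)^{q-2}a(0)\to\kappa_k$ as $r\to0$, and such that every sequence $r_j\to0$ has a subsequence along which
\[
\frac{u(r_j\,\cdot)}{h(r_j)}\to U\in\mathcal U_k\qquad\text{in }C^1_\loc(\R^2).
\]
\end{prop}

We call $k$ the \emph{multiplicity} of the zero. Note that $u$ has exactly $2k$ zeros on every small circle around the origin, and that $k\ge2$ if and only if the zero is singular.

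\begin{coro}\label{coro:finite}
A nontrivial solution of \eqref{LE} on a domain has finitely many singular zeros. It is regular if and only if all of them lie on the boundary and have multiplicity $2$.
\end{coro}
\begin{proof}
By Proposition \ref{prop:blow} and connectedness, the solution does not vanish on any open set. The $C^1$ convergence on the unit circle then shows that singular zeros are isolated in $\overline\Omega$.

At a singular zero on the boundary, oddness gives $u(y)=c\,y_1y_2+O(|y|^{1+q})$ in a chart. Here $c\ne0$ exactly when the tangential derivative of $\partial_\nu u$ is nonzero. On the other hand, $c\neq0$ is equivalent to $d_k=2$, that is, to $k=2$.
\end{proof}

\begin{defi}
Let $k\ge2$ and $0<\eps<1/4$. We say that $(u,a)$ is \emph{$(k,\eps)$-conical in $B_\rho$} if for every $0<r<\eps\rho$ there are $h>0$ and $U\in\mathcal U_k$ such that
\[
\Big\|\frac{u(r\,\cdot)}h-U\Big\|_{C^1(\overline{B_{1/\eps}})}\le\eps,\qquad \big\|r^2h^{q-2}a(r\,\cdot)-\kappa_k\big\|_{L^\infty(B_{1/\eps})}\le\eps .
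\]
\end{defi}

By Proposition \ref{prop:blow}, at a zero of multiplicity $k$ this condition holds for any given $\eps$, provided that $\rho$ is small.

\begin{lm}\label{lm:con}
Let $\eps$ be sufficiently small, depending on $k$. If $(u,a)$ is $(k,\eps)$-conical in $B_\rho$ and $0<r<\eps\rho$, then $u$ has exactly $2k$ zeros on $\partial B_r$, none of them singular, and
\begin{equation}\label{L1bound}
\int_{B_{4r}\setminus B_{r/2}}a\,f'(u)\le C_k .
\end{equation}
Moreover, being $(k,\eps)$-conical in $B_\rho$ is preserved under $C^1_\loc$ convergence of $u$ and uniform convergence of $a$ to a positive function.
\end{lm}
\begin{proof}
The first two claims follow from the compactness of $\mathcal U_k$ and from Lemma \ref{lm:int}(a). For the last one, fix $r$. The first inequality in the definition bounds $h$ from above, and the second bounds it away from zero. So we can pass to the limit in $h$ and $U$.
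\end{proof}

\section{A weighted estimate}\label{sec:4}

Let $k\ge2$ and $U\in\mathcal U_k$. The potential $\kappa_kf'(U)$ is homogeneous of degree $-2$, and its restriction to the unit circle is in $L^p$. Hence the operator
\[
\mathcal A_U=-\partial_\theta^2-\kappa_kf'(U)
\]
on the circle has a discrete spectrum, which depends only on $k$. We fix exponents $\sigma_k$ and $\mu_k$ whose squares are not eigenvalues, and such that
\begin{equation}\label{exponents}
d_k-1<\mu_k<d_k,\qquad 0<\sigma_k<\mu_k-1,\qquad \sigma_k>1\ \text{ if }k\ge3 .
\end{equation}
This is possible because $d_k>2$ for $k\ge3$.

\begin{lm}\label{lm:liou}
Let $\phi\in W^{2,p}_\loc$ solve $-\Delta\phi=\kappa_kf'(U)\phi$ on the set indicated below. Then $\phi\equiv0$ in each of the following cases:
\begin{itemize}
\item[(i)] the set is $\R^2\setminus\{0\}$, and $|\phi|\le|y|^\beta$ with $\beta=\mu_k$ or $\beta=-\sigma_k$;
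\item[(ii)] the set is $\{|y|\ge1\}$, $|\phi|\le|y|^{-\sigma_k}$, and on the unit circle $\phi$ is either zero or an eigenfunction of $\mathcal A_U$ with eigenvalue less than $\sigma_k^2$.
\end{itemize}
\end{lm}
\begin{proof}
Expand $\phi(e^t,\theta)$ in an orthonormal basis of eigenfunctions of $\mathcal A_U$. A coefficient $c(t)$ with eigenvalue $\lambda$ solves $c''=\lambda c$.

In case (i), $|c|\le Ce^{\beta t}$ on $\R$, with $\beta\neq0$ and $\beta^2\ne\lambda$. This forces $c=0$.

In case (ii), $|c|\le Ce^{-\sigma_kt}$ for $t\ge0$. If $\lambda<\sigma_k^2$, this forces $c=0$. Otherwise $c(0)=0$, so $c$ is a multiple of $\sinh(\sqrt\lambda\,t)$, and again $c=0$.
\end{proof}

We now transfer this rigidity to conical functions. Proving weighted estimates by blow-up is a standard device, see for example \cite{PR}. The point to notice is that in case (ii) below the two functions may be close to different elements of $\mathcal U_k$, which may also change with the scale.

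\begin{prop}\label{prop:weight}
Let $k\ge2$. For all sufficiently small $\eps>0$ the following holds. Let $(u,a)$ and $(\tilde u,\tilde a)$ be $(k,\eps)$-conical in $B_\rho$, and let $\phi\in W^{2,p}_\loc(B_\rho\setminus\{0\})$ solve
\[
-\Delta\phi=a\,f[u,\tilde u]\,\phi+g .
\]
Assume that either
\[
\text{\rm(i)}\ \ \tilde u=u\ \text{ and }\ \beta=-\sigma_k,\qquad\text{or}\qquad\text{\rm(ii)}\ \ \phi=u-\tilde u\ \text{ and }\ \beta=\mu_k .
\]
If $|y|^{-\beta}\phi$ is bounded, then
\[
\sup_{0<|y|<\rho}|y|^{-\beta}|\phi|\le 2\sup_{\eps\rho\le|y|<\rho}|y|^{-\beta}|\phi|+\frac1\eps\sup_{0<|y|<\rho}|y|^{2-\beta}|g| .
\]
\end{prop}
\begin{proof}
Suppose that the estimate fails along a sequence $\eps_j\to0$, and call $S_j$ its left-hand side. Choose $y_j$ with $|y_j|^{-\beta}|\phi_j(y_j)|>S_j/2$. Then $r_j:=|y_j|<\eps_j\rho_j$. Let $h_j$ be a normalizing constant for $u_j$ at scale $r_j$, and set
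\[
\hat\phi_j=\frac{\phi_j(r_j\,\cdot)}{S_jr_j^\beta},\qquad \hat u_j=\frac{u_j(r_j\,\cdot)}{h_j},\qquad \hat v_j=\frac{\tilde u_j(r_j\,\cdot)}{h_j}.
\]
Along a subsequence, $\hat u_j\to U\in\mathcal U_k$ in $C^1_\loc(\R^2)$. On $B_{1/\eps_j}\setminus\{0\}$ we have $|\hat\phi_j|\le|y|^\beta$ and
\[
-\Delta\hat\phi_j=(\kappa_k+o(1))\,f[\hat u_j,\hat v_j]\,\hat\phi_j+O(\eps_j|y|^{\beta-2}).
\]
By \eqref{dd} and Lemma \ref{lm:int}, the potentials are bounded in $L^p_\loc(\R^2\setminus\{0\})$. By (L1), $\hat\phi_j$ subconverges locally uniformly to some $\hat\phi$ with $|\hat\phi|\le|y|^\beta$. This limit is nonzero at some point of the unit circle.

If $\hat v_j\to U$ locally uniformly on $\R^2\setminus\{0\}$, then $-\Delta\hat\phi=\kappa_kf'(U)\hat\phi$, contrary to Lemma \ref{lm:liou}(i). This settles case (i).

In case (ii) we have $\hat u_j-\hat v_j=t_j\hat\phi_j$ with $t_j=S_jr_j^\beta/h_j$. By the previous paragraph, $t_j$ stays away from zero. Since $\tilde u_j$ is conical too, $\hat v_j=s_j\check v_j$ with $s_j>0$ and $\check v_j\to\tilde U\in\mathcal U_k$ along a subsequence. Therefore
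\[
\hat\phi_j=\frac1{t_j}\,\hat u_j-\frac{s_j}{t_j}\,\check v_j .
\]
The first coefficient is bounded. So is the second, because $\hat\phi_j$ is bounded on the unit circle. Hence $\hat\phi$ is a linear combination of $U$ and $\tilde U$, and it is homogeneous of degree $d_k$. As $|\hat\phi|\le|y|^{\mu_k}$ on the whole plane and $\mu_k<d_k$, we get $\hat\phi=0$, a contradiction.
\end{proof}

For each $k\ge2$ we fix $\eps_k$ so small that Lemma \ref{lm:con} and Proposition \ref{prop:weight} apply.

\section{A Sard-type result}\label{sec:5}

In this section $\Omega$ is a domain and $K$ is a closed disc centered at a point of $\partial\Omega$. Let $X$ be the Fr\'echet space of smooth vector fields on $\R^2$ supported in $K$, and let $X_0=\{\xi\in X:\|\nabla\xi\|_{L^\infty}\le1/2\}$. For $\xi\in X_0$, the map $T_\xi=\id+\xi$ is a diffeomorphism of the plane which preserves $K$ and is the identity outside $K$. We write $A_\xi,J_\xi$ for $A_{T_\xi},J_{T_\xi}$.

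\begin{prop}\label{prop:sard}
Let $\mathcal B$ be the set of those $\xi\in X_0$ for which there is a bad pair $(T_\xi,u)$ such that $u$ has no singular zero in $K$. Then $\mathcal B$ is meagre in $X$.
\end{prop}

The proof occupies the rest of the section.

\subsection{A countable decomposition}
Fix a countable family of charts with images disjoint from $K$. We require that the interior charts cover $\Omega\setminus K$ and the boundary charts cover $\partial\Omega\setminus K$. We also require the family to be stable under restriction to discs with rational center and radius, followed by recentering. For boundary charts, centers are taken on the horizontal axis.

A \emph{configuration} consists of a rational $\rho>0$, integers $M\ge1$ and $I\ge0$, integers $k_1,\dots,k_I\ge2$, and charts $\Phi_1,\dots,\Phi_I$ of the family, with radius $2\rho$ and disjoint images. There are countably many configurations. We abbreviate $\eps_{k_i},\mu_{k_i},\sigma_{k_i}$ to $\eps_i,\mu_i,\sigma_i$.

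Given a configuration, let $Y$ be the set of triples $z=(\xi,u,c)$, where $c=(c_1,\dots,c_I)$, with the following properties:
\begin{itemize}
\item $\xi\in X_0$ and $(T_\xi,u)$ is a pair;
\item $c_i\in\overline{B_{\rho/2}}$, and $c_i$ is on the horizontal axis if $\Phi_i$ is a boundary chart;
\item with $u_i(y)=u(\Phi_i(c_i+y))$ and $a_i(y)=|\Phi_i'(c_i+y)|^2$, the couple $(u_i,a_i)$ is $(k_i,\eps_i)$-conical in $B_\rho$, and
\begin{equation}\label{growth}
|u_i(y)|+|y|\,|\nabla u_i(y)|\le M|y|^{\mu_i}\qquad\text{in }B_\rho .
\end{equation}
\end{itemize}
For any function $G$, we similarly write $G_i(y)=G(\Phi_i(c_i+y))$. The points of $\Sigma_z=\{\Phi_i(c_i):1\le i\le I\}$ are singular zeros of $u$. By Lemma \ref{lm:con}, their multiplicities are $k_1,\dots,k_I$.

We give $Y$ the topology of $X\times C^2(\overline\Omega)\times\R^{2I}$, which is separable and metrizable. By Lemmas \ref{lm:comp} and \ref{lm:con}, the projection $\pi(z)=\xi$ is a proper map from $Y$ to $X$. In particular, it is closed.

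Let $Y'$ be the set of $z\in Y$ such that $u$ has no singular zero outside $\Sigma_z$. This set is open in $Y$. Indeed, if $z_j\to z\in Y'$, the singular zeros of $u_j$ can accumulate only at $\Sigma_z$. By Lemma \ref{lm:con}, none of them lies in the punctured discs $0<|y|<\eps_i\rho$ associated with $z_j$.

\subsection{Jacobi fields with poles}
For $z\in Y'$, let $\mathcal J_z$ be the space of functions $G\in W^{2,p}_\loc(\overline\Omega\setminus\Sigma_z)$ such that
\begin{equation}\label{jacobi}
-\dv(A_\xi\nabla G)=J_\xi f'(u)\,G\ \text{ in }\Omega\setminus\Sigma_z,\qquad G=0\ \text{ on }\partial\Omega\setminus\Sigma_z,\qquad G_i=O(|y|^{-\sigma_i}).
\end{equation}
Let $\|G\|_z$ be the supremum of $|G|$ outside the sets which correspond to $|y|<\eps_i\rho$ in the charts. By Proposition \ref{prop:weight}(i),
\begin{equation}\label{pole}
|G_i(y)|\le C\,\|G\|_z\,|y|^{-\sigma_i}\qquad\text{for }0<|y|<\rho,
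\end{equation}
where $C$ depends only on the configuration. In particular, $\|\cdot\|_z$ is a norm.

\begin{lm}\label{lm:usc}
Let $z_j\to z$ in $Y'$, and let $G^j\in\mathcal J_{z_j}$ with $\|G^j\|_{z_j}=1$. Then a subsequence converges on $\overline\Omega\setminus\Sigma_z$, locally uniformly and in $H^1_\loc$, to some $G\in\mathcal J_z$ with $\|G\|_z=1$. Consequently, each $\mathcal J_z$ has finite dimension, and
\[
Z=\{z\in Y':\mathcal J_z\ne\{0\}\}
\]
is closed in $Y'$.
\end{lm}
\begin{proof}
The convergence follows from \eqref{pole}, Lemma \ref{lm:int}(a) and (L1). Taking $z_j=z$ shows that the unit sphere of $\mathcal J_z$ is compact.
\end{proof}

The next lemma shows that a failure of regularity has the same effect as degeneracy.

\begin{lm}\label{lm:exist}
Every $\xi\in\mathcal B$ belongs to $\pi(Z)$ for some configuration.
\end{lm}
\begin{proof}
Let $(T_\xi,u)$ be a bad pair with no singular zero in $K$. By Corollary \ref{coro:finite}, Proposition \ref{prop:blow} and the inequality $\mu_k<d_k$, there are a configuration and a vector $c$ such that $z=(\xi,u,c)\in Y'$. Here we use boundary charts exactly for the singular zeros on $\partial\Omega$. We must show that $\mathcal J_z\ne\{0\}$.

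If $u$ is regular, then it is degenerate. By (L1), an $H^1_0$ solution of the linearized equation is bounded and lies in $W^{2,p}(\Omega)$. So it belongs to $\mathcal J_z$.

Suppose now that $u$ is not regular. By Corollary \ref{coro:finite}, we may assume that either $\Phi_1$ is an interior chart or $k_1\ge3$. Choose $r_j\to0$ along which each $u_i$ has a blow-up $U_i\in\mathcal U_{k_i}$.

We claim that $\mathcal A_{U_1}$ has an eigenfunction $\omega$ with eigenvalue less than $\sigma_1^2$, which is odd if $\Phi_1$ is a boundary chart. For an interior chart, take the first eigenfunction, whose eigenvalue is non-positive. For a boundary chart, $U_1$ is odd, so the potential is even. Testing with $\sin\theta$ shows that the lowest odd eigenvalue is at most $1$, and $1<\sigma_1^2$ by \eqref{exponents}.

Let $\Omega_j$ be obtained from $\Omega$ by removing the set $|y|\le r_j$ in each chart. We look for a solution $G^j\in H^1(\Omega_j)$ of the equation in \eqref{jacobi} which equals a multiple $t_j\omega$ on the first circle (or half-circle), and vanishes on the rest of $\partial\Omega_j$. The potential is in $L^p(\Omega_j)$ and $t_j$ is a free parameter, so this is a Fredholm problem of index one. It therefore has a solution $G^j\not\equiv0$. By (L1), applied after reflection in the boundary charts, $G^j$ is continuous on $\overline{\Omega_j}$.

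Let $\varrho$ be continuous on $\overline\Omega$, positive outside $\Sigma_z$, and equal to $|y|^{\sigma_i}$ for $|y|<\rho$ in the $i$-th chart. Normalize $G^j$ by $\max\varrho\,|G^j|=1$, and let $x_j$ be a maximum point. If a subsequence of $x_j$ stays away from $\Sigma_z$, then (L1) yields a nonzero limit in $\mathcal J_z$, and the proof is complete.

Otherwise we may assume that $x_j$ lies in the $i$-th chart, at a distance $s_j\to0$ from the origin, with $s_j\ge r_j$. By Proposition \ref{prop:blow} and Lemma \ref{lm:int}, the rescaled potentials $r^2a_i(r\,\cdot)f'(u_i(r\,\cdot))$ subconverge in $L^p_\loc(\R^2\setminus\{0\})$ as $r\to0$, to $\kappa_{k_i}f'(U)$ with $U$ the corresponding blow-up. There are two cases.

If $s_j/r_j\to\infty$, then $s_j^{\sigma_i}G^j_i(s_j\,\cdot)$ subconverges on $\R^2\setminus\{0\}$ to a nonzero solution bounded by $|y|^{-\sigma_i}$. This contradicts Lemma \ref{lm:liou}(i).

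If $s_j/r_j$ is bounded, consider $r_j^{\sigma_i}G^j_i(r_j\,\cdot)$ on $\{|y|\ge1\}$. Its values on the unit circle are a bounded multiple of $\omega$ if $i=1$, and are zero if $i\neq1$. By (L1), it subconverges locally uniformly up to the circle. The limit is a nonzero solution for the potential $\kappa_{k_i}f'(U_i)$, bounded by $|y|^{-\sigma_i}$. This contradicts Lemma \ref{lm:liou}(ii).
\end{proof}

For $z\in Y'$, $G\in\mathcal J_z$ and $\eta\in X$, we define the bilinear pairing
\[
\mathcal P_z(G,\eta)=\int_{\Omega\cap K}\Big(\dot A\,\nabla u\cdot\nabla G-\dot J\,f(u)\,G\Big),\qquad (\dot A,\dot J)=\frac d{ds}\Big|_{s=0}(A_{\xi+s\eta},J_{\xi+s\eta}).
\]
It is continuous with respect to the convergence in Lemma \ref{lm:usc}.

\begin{lm}\label{lm:pair}
If $G\in\mathcal J_z$ and $\mathcal P_z(G,\eta)=0$ for all $\eta\in X$, then $G=0$.
\end{lm}
\begin{proof}
Let $\bar u,\bar G,\bar\eta$ be the compositions of $u,G,\eta$ with $T_\xi^{-1}$. Since $T_{\xi+s\eta}=(\id+s\bar\eta)\circ T_\xi$, a change of variables and \eqref{had2} give
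\[
\mathcal P_z(G,\eta)=-\int_{\partial T_\xi(\Omega)}(\bar\eta\cdot\nu)\,\partial_\nu\bar u\,\partial_\nu\bar G .
\]
The field $\bar\eta$ is an arbitrary element of $X$, and $\partial_\nu\bar u\neq0$ on the part of the boundary inside $K$. Thus $\partial_\nu\bar G=0$ on an arc. Since $T_\xi(\Omega)\setminus\Sigma_z$ is connected, (L2) gives $\bar G=0$.
\end{proof}

\subsection{Difference quotients}
Let $E\subset X$ be a finite-dimensional subspace, with a norm $|\cdot|$. For $z,\tilde z\in Y$ with $\xi-\tilde\xi\in E$, we put
\[
\delta(z,\tilde z)=|\xi-\tilde\xi|+\|u-\tilde u\|_{L^\infty(\Omega)}+|c-\tilde c| .
\]

\begin{lm}\label{lm:quot}
Let $z^j\ne\tilde z^j$ be two sequences in $Y$, both converging to $z\in Y'$, with $\xi^j-\tilde\xi^j\in E$. Put $\delta_j=\delta(z^j,\tilde z^j)$. Then, along a subsequence,
\[
\frac{z^j-\tilde z^j}{\delta_j}\to(\eta,\phi,\zeta)\qquad\text{in }E\times C(\overline\Omega)\times\R^{2I},
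\]
and the limit has the following properties:
\begin{itemize}
\item[(i)] $\mathcal P_z(G,\eta)=0$ for every $G\in\mathcal J_z$;
\item[(ii)] if $\eta=0$, then $\phi\in\mathcal J_z\setminus\{0\}$.
\end{itemize}
\end{lm}
\begin{proof}
The first and third components converge along a subsequence. The functions $\phi^j=(u^j-\tilde u^j)/\delta_j$ are bounded by $1$. They satisfy \eqref{diff} divided by $\delta_j$, whose right-hand side is bounded in $L^\infty$. By Lemma \ref{lm:int}(a) and (L1), they subconverge locally uniformly on $\overline\Omega\setminus\Sigma_z$. The limit $\phi\in W^{2,p}_\loc(\overline\Omega\setminus\Sigma_z)$ vanishes on $\partial\Omega$ and solves
\begin{equation}\label{lin}
-\dv(A_\xi\nabla\phi)-J_\xi f'(u)\,\phi=\dv(\dot A\,\nabla u)+\dot J\,f(u),
\end{equation}
with $\dot A,\dot J$ as in the definition of $\mathcal P_z$.

\medskip\noindent\emph{Step 1: behavior at the singular zeros.}
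Fix $i$. The functions $u_i^j$ and $\tilde u_i^j$ are each centered at their own singular zero. Their difference $\psi^j=u_i^j-\tilde u_i^j$ satisfies $|\psi^j|\le C\delta_j$ in $B_\rho$, and
\[
-\Delta\psi^j=a_i^j\,f[u_i^j,\tilde u_i^j]\,\psi^j+g^j,\qquad g^j=(a_i^j-\tilde a_i^j)\,f(\tilde u_i^j).
\]
The weight is Lipschitz, so \eqref{growth} and $\mu_i<\gamma$ give
\[
|g^j|\le C\delta_j|y|^{\mu_i(q-1)}\le C\delta_j|y|^{\mu_i-2}.
\]
Also, $|y|^{-\mu_i}\psi^j$ is bounded, again by \eqref{growth}. Proposition \ref{prop:weight}(ii) now yields $|\psi^j|\le C\delta_j|y|^{\mu_i}$, with $C$ independent of $j$.

For $|y|\le\rho/2$ and $j$ large, we have
\[
\phi^j\big(\Phi_i(c_i^j+y)\big)=\frac{\psi^j(y)}{\delta_j}-\frac{\tilde u_i^j(y+c_i^j-\tilde c_i^j)-\tilde u_i^j(y)}{\delta_j}.
\]
By \eqref{growth}, this is at most $C(|y|+\delta_j)^{\mu_i-1}$ in absolute value. Since $\mu_i>1$ and $\delta_j\to0$, the convergence $\phi^j\to\phi$ is uniform on $\overline\Omega$. In particular,
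\begin{equation}\label{normone}
|\eta|+\|\phi\|_{L^\infty(\Omega)}+|\zeta|=1 .
\end{equation}
In the limit we also obtain
\begin{equation}\label{decay}
|\phi_i(y)|\le C|y|^{\mu_i-1},\qquad |\phi_i(y)+\zeta_i\cdot\nabla u_i(y)|\le C|y|^{\mu_i}.
\end{equation}

\medskip\noindent\emph{Step 2: proof of {\rm(i)}.}
For small $r$, let $\chi$ be a cut-off function which vanishes for $|y|\le r$ in each chart, equals $1$ outside the sets $|y|\le2r$, and satisfies $|\nabla\chi|\le C/r$. We test \eqref{lin} with $\chi G$ and \eqref{jacobi} with $\chi\phi$, and subtract. This gives
\[
-\mathcal P_z(G,\eta)=\int_\Omega(G\,\nabla\phi-\phi\,\nabla G)\cdot\nabla\chi .
\]
By Caccioppoli's inequality and \eqref{L1bound}, the $L^2$ norms of $\nabla\phi_i$ and $\nabla G_i$ on $B_{2r}\setminus B_r$ are controlled by the suprema of $|\phi_i|$ and $|G_i|$ on $B_{4r}\setminus B_{r/2}$. Thus, by \eqref{pole} and \eqref{decay}, the right-hand side is $O(\sum_ir^{\mu_i-1-\sigma_i})$. By \eqref{exponents}, it tends to zero with $r$.

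\medskip\noindent\emph{Step 3: proof of {\rm(ii)}.}
If $\eta=0$, then $\phi\in\mathcal J_z$ by \eqref{lin}. Suppose that $\phi=0$. Then \eqref{decay} gives $\zeta_i\cdot\nabla u_i=O(|y|^{\mu_i})$. Let $h$ be the function of Proposition \ref{prop:blow} for $u_i$. On compact sets,
\[
\zeta_i\cdot\nabla\Big(\frac{u_i(r\,\cdot)}{h(r)}\Big)=O\big(r^{\mu_i+1-d_{k_i}+o(1)}\big)\to0 .
\]
So $\zeta_i\cdot\nabla U\equiv0$ for some $U\in\mathcal U_{k_i}$. The origin is an isolated singular zero of $U$, hence $\zeta_i=0$. This holds for each $i$, and contradicts \eqref{normone}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sard}}
By Lemma \ref{lm:exist}, it is enough to show that $\pi(Z)$ is meagre for each configuration. Since $Z$ is a separable metric space, it suffices to find, for each $z_0\in Z$, a neighborhood $\mathcal O$ of $z_0$ in $Z$ such that $\pi(\mathcal O)$ is nowhere dense.

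Let $n=\dim\mathcal J_{z_0}\ge1$. By Lemma \ref{lm:pair}, there is a subspace $E\subset X$ of dimension $n$ such that $\mathcal P_{z_0}$ is non-degenerate on $\mathcal J_{z_0}\times E$. Choose $n$ points of $\Omega\setminus\Sigma_{z_0}$ such that evaluation at these points, denoted by $e(\cdot)\in\R^n$, is injective on $\mathcal J_{z_0}$. We claim that, if $\mathcal O$ is small enough, then:
\begin{itemize}
\item[(a)] $\delta(z,\tilde z)\le C\,|e(u)-e(\tilde u)|$ for all $z,\tilde z\in\mathcal O$ with $\xi-\tilde\xi\in E$;
\item[(b)] for all $z\in\mathcal O$ and $G\in\mathcal J_z\setminus\{0\}$, the functional $\mathcal P_z(G,\cdot)$ does not vanish identically on $E$.
\end{itemize}
Property (b) follows from Lemma \ref{lm:usc}. If (a) failed in every neighborhood, Lemma \ref{lm:quot} would give a limit $(\eta,\phi,\zeta)$ at $z_0$ with $e(\phi)=0$. By part (i) of that lemma and the choice of $E$, we would have $\eta=0$. By part (ii), $\phi$ would then be a nonzero element of $\mathcal J_{z_0}$, contrary to the choice of $e$.

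As $Y'$ is open in $Y$ and $Z$ is closed in $Y'$, we may take $\mathcal O$ closed in $Y$. Then $\pi(\mathcal O)$ is closed. We conclude by showing that it meets each affine space $\xi_*+E$ in a set of $n$-dimensional measure zero, so that its interior is empty.

Set
\[
S=\{e(u):z=(\xi,u,c)\in\mathcal O,\ \xi\in\xi_*+E\}\subset\R^n .
\]
This set is $\sigma$-compact, because $\pi$ is proper. By (a), each $s\in S$ comes from a unique $z(s)$, and the map $\Xi(s)=\xi(s)-\xi_*$ is Lipschitz from $S$ to $E$. We extend $\Xi$ to a Lipschitz map on $\R^n$.

Let $s\in S$ be a density point of $S$ at which $\Xi$ is differentiable. Given a unit vector $v$, there are $s_j\in S\setminus\{s\}$ with $s_j\to s$ and $(s_j-s)/|s_j-s|\to v$. By (a) and the definition of $\delta$, the quantity $\delta(z(s_j),z(s))$ is comparable to $|s_j-s|$. By Lemma \ref{lm:comp}, $z(s_j)\to z(s)$ in $Y$. Lemma \ref{lm:quot}(i) therefore gives
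\[
\mathcal P_{z(s)}\big(G,\nabla\Xi(s)\,v\big)=0\qquad\text{for all }G\in\mathcal J_{z(s)} .
\]
Since $\mathcal J_{z(s)}\ne\{0\}$, property (b) shows that $\nabla\Xi(s)$ is not surjective. By the theorems of Rademacher and Lebesgue, the Jacobian of $\Xi$ thus vanishes almost everywhere on $S$. By the area formula, $\Xi(S)$ has measure zero, as required. \qed

\section{Proofs of the main results}\label{sec:6}

\subsection{Proof of Theorem A}
For $x$ in a countable dense subset of $\partial\Omega_0$ and for $n\ge1$, let $\mathcal F_{x,n}$ be the set of $T\in\Emb^\ell(\Omega_0)$ for which there is a bad pair $(T,u)$ with
\[
|\nabla u|\ge1/n\qquad\text{on }\overline{\Omega_0}\cap B_{1/n}(x).
\]
By Corollary \ref{coro:finite}, every $T$ which admits a bad pair belongs to one of these sets. Each $\mathcal F_{x,n}$ is closed, by Lemmas \ref{lm:comp} and \ref{lm:stab}(i).

Suppose that $\mathcal F_{x,n}$ has an interior point $T$. Let $\Omega=T(\Omega_0)$, and let $K$ be a closed disc centered at $T(x)$, so small that $T^{-1}(K\cap\overline\Omega)\subset B_{1/n}(x)$. Then $T_\xi\circ T\in\mathcal F_{x,n}$ for all $\xi$ in a neighborhood of $0$ in $X$. This neighborhood is contained in $\mathcal B$, which contradicts Proposition \ref{prop:sard} and Baire's theorem. Hence each $\mathcal F_{x,n}$ is nowhere dense, and a generic $T$ admits no bad pair.

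For such a $T$, the set of solutions is compact in $C^2$ by Lemma \ref{lm:comp}. On this set the $L^1$ and $C^2$ topologies therefore agree. Each nontrivial solution is isolated by Lemma \ref{lm:stab}(ii), and the finiteness statement follows from compactness. \qed

\subsection{Proof of Theorem B}
The condition $\lambda(u)\le\Lambda$ is a positive lower bound on the $L^q$ norm, so it passes to limits of pairs. If $T\in\mathcal G_\Lambda$, then only finitely many solutions satisfy it, by Lemmas \ref{lm:comp} and \ref{lm:stab}(ii). Since the $q$-spectrum is unbounded \cite{BF}, the first assertion follows from the second by intersecting over integer $\Lambda$.

\medskip\noindent\emph{Openness.}
Let $T_j\to T\in\mathcal G_\Lambda$. By Lemmas \ref{lm:comp} and \ref{lm:stab}(i), for $j$ large all pairs $(T_j,u_j)$ with eigenvalue at most $\Lambda$ are good. Suppose that $(T_j,u_j)$ and $(T_j,v_j)$ have the same eigenvalue, not exceeding $\Lambda$. Their limits along a subsequence agree up to sign, since $T\in\mathcal G_\Lambda$. Lemma \ref{lm:stab}(ii) then gives $u_j=\pm v_j$ for $j$ large. So $T_j\in\mathcal G_\Lambda$ for $j$ large.

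\medskip\noindent\emph{Density.}
By Theorem A, it suffices to approximate a map $T$ which admits no bad pair. Let $\pm u_1,\dots,\pm u_n$ be the distinct solutions in $\Omega=T(\Omega_0)$ with eigenvalue at most $\Lambda$.

The functions $(\partial_\nu u_i)^2$ are pairwise distinct. Otherwise $\partial_\nu u_i=\pm\partial_\nu u_l$ on an arc, for some $i\ne l$. The difference $u_i\mp u_l$ solves a linear equation with potential $f[u_i,\pm u_l]\in L^p(\Omega)$, so it would vanish by (L2). We can thus choose $\eta\in C_c^\infty(\R^2;\R^2)$ such that the numbers
\[
b_i=\frac12\int_{\partial\Omega}(\eta\cdot\nu)(\partial_\nu u_i)^2
\]
are pairwise distinct.

Let $s$ be small, and consider a pair $(\id+s\eta,v)$ on $\Omega$ with eigenvalue at most $\Lambda$. By Lemma \ref{lm:comp}, $v$ is close to one of the functions $\pm u_i$. By Lemma \ref{lm:stab}, the pair is good, it is the only one close to that function, and $\|v\mp u_i\|_{H^1_0}\le C|s|$. Since $u_i$ is a critical point of the $C^1$ functional $\mathfrak F$, formula \eqref{had1} shows that the energy of the pair is
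\[
\int_\Omega\Big(\frac12A_{\id+s\eta}\nabla v\cdot\nabla v-\frac1qJ_{\id+s\eta}|v|^q\Big)=\mathfrak F(u_i)-s\,b_i+o(s).
\]
For small $s\ne0$, different indices $i$ give different energies, and hence different eigenvalues. So $(\id+s\eta)\circ T\in\mathcal G_\Lambda$. \qed

\subsection{Proof of Theorem C}
Let $\|\cdot\|$ be the norm of $H^{-1}(\Omega)$ for which $-\Delta\colon H^1_0\to H^{-1}$ is an isometry. We recall the following facts from \cite{Br1,Br2}. Equation \eqref{PME} is the gradient flow in $H^{-1}$ of the convex functional $\Psi(w)=\frac1{m+1}\int_\Omega|w|^{m+1}$. Its solution is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$. For every $t>0$ we have $|w|^{m-1}w\in H^1_0(\Omega)$, and the equation holds with the right derivative in time. The function $\Psi(w)$ is locally Lipschitz on $(0,\infty)$, and $\frac d{dt}\Psi(w)=-\|\partial_tw\|^2$ almost everywhere.

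Define $s$ by $(m-1)t=e^{(m-1)s}$, and put $\vartheta(s)=e^sw(t)$ and $v=|\vartheta|^{m-1}\vartheta$. Then $\vartheta=f(v)$, and
\begin{equation}\label{resc}
\vartheta'=\Delta v+f(v),\qquad \frac d{ds}\mathcal E(\vartheta)=-\|\vartheta'\|^2,\qquad\text{where }\ \mathcal E(\vartheta)=\Psi(\vartheta)-\frac12\|\vartheta\|^2 .
\end{equation}
By monotonicity of $\partial\Psi$, the distance between two solutions of the first equation grows at most like $e^s$. Applying this to time translates of $\vartheta$, we get
\begin{equation}\label{speed}
\|\vartheta'(s+1)\|^2\le e^2\int_s^{s+1}\|\vartheta'\|^2 .
\end{equation}

\medskip\noindent\emph{Convergence.}
Since $m>1$, the functional $\mathcal E$ is bounded below and coercive. By \eqref{resc} and \eqref{speed}, $\vartheta$ stays bounded in $H^{-1}$ and $\|\vartheta'\|\to0$ as $s\to\infty$. From $-\Delta v=\vartheta-\vartheta'$ we see that $v$ stays bounded in $H^1_0$. Hence the orbit of $\vartheta$ is precompact in $H^{-1}$, and each limit point has the form $f(u)$, with $u$ a solution of \eqref{LE}.

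The set of limit points is connected, and it is countable by Theorem A. So it is a single point $f(u)$. Using $-\Delta v=\vartheta-\vartheta'$ again, we get $v\to u$ in $H^1_0(\Omega)$.

\medskip\noindent\emph{The limit is not zero.}
We use the known monotonicity of the Rayleigh quotient, see for instance \cite{BB}. We have
\[
\tfrac12\tfrac d{dt}\|w\|^2=-(m+1)\Psi(w),\qquad\text{whence}\qquad (m+1)\Psi(w)\le\|w\|\,\|\partial_tw\| .
\]
It follows that $\Psi(w)/\|w\|^{m+1}$ is non-increasing as long as $w\neq0$. Moreover,
\[
\frac d{dt}\|w\|^{1-m}=(m^2-1)\,\frac{\Psi(w)}{\|w\|^{m+1}} .
\]
Starting from a small $t_0>0$ with $w(t_0)\ne0$, we deduce that $w$ never vanishes and that $\|w\|^{1-m}\le C(1+t)$. Thus $\|\vartheta\|$ stays away from zero, and $u\not\equiv0$.

\medskip\noindent\emph{The rate.}
The function $\mathsf e(s)=\mathcal E(\vartheta(s))-\mathcal E(f(u))$ decreases to zero. We use the convexity of $\Psi$ and of $\|\cdot\|^2$, then \eqref{dd}, and finally Lemmas \ref{lm:int} and \ref{lm:stab}(iii). For large $s$ this gives
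\[
\mathsf e\le\int_\Omega(v-u)\big(f(v)-f(u)\big)\le C\int_\Omega|u|^{q-2}(v-u)^2\le C\|v-u\|_{H^1_0}^2\le C\|\vartheta'\|^2=-C\,\mathsf e' .
\]
So $\mathsf e$ decays exponentially in $s$. By \eqref{speed} the same is true of $\|\vartheta'\|$, and by Lemma \ref{lm:stab}(iii) it is true of $\|v-u\|_{H^1_0}$. In the variable $t$, this is the stated estimate. \qed

\appendix

\section{Two integral identities}

The following formulas of Hadamard type are classical. We include the computation because of the low regularity of the potential.

\begin{lm}
Let $u$ solve \eqref{LE} on a domain $\Omega$, and let $\eta\in C_c^\infty(\R^2;\R^2)$. Let $\dot A=(\dv\eta)\,\mathrm{Id}-\nabla\eta-\nabla\eta^\top$ and $\dot J=\dv\eta$ be the derivatives of $A_{\id+s\eta}$ and $J_{\id+s\eta}$ at $s=0$. Then
\begin{equation}\label{had1}
\int_\Omega\Big(\frac12\dot A\,\nabla u\cdot\nabla u-\frac1q\dot J\,|u|^q\Big)=-\frac12\int_{\partial\Omega}(\eta\cdot\nu)(\partial_\nu u)^2 .
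\end{equation}
Assume in addition that $u$ has no singular zero on the support of $\eta$. Let $G$ be a $W^{2,p}$ solution of $-\Delta G=f'(u)G$ near this support, vanishing on $\partial\Omega$. Then
\begin{equation}\label{had2}
\int_\Omega\Big(\dot A\,\nabla u\cdot\nabla G-\dot J\,f(u)\,G\Big)=-\int_{\partial\Omega}(\eta\cdot\nu)\,\partial_\nu u\,\partial_\nu G .
\end{equation}
\end{lm}
\begin{proof}
For $G\in W^{2,p}$, the field $Q=(\nabla u\cdot\nabla G)\,\eta-(\eta\cdot\nabla u)\nabla G-(\eta\cdot\nabla G)\nabla u$ is in $W^{1,p}$, and
\[
\dv Q=\dot A\,\nabla u\cdot\nabla G-(\eta\cdot\nabla u)\,\Delta G-(\eta\cdot\nabla G)\,\Delta u .
\]
If $G$ vanishes on $\partial\Omega$, then $Q\cdot\nu=-(\eta\cdot\nu)\,\partial_\nu u\,\partial_\nu G$ there. For $G=u$, the last two terms of $\dv Q$ add up to $\frac2q\,\eta\cdot\nabla|u|^q$. In the setting of \eqref{had2} they add up to $\eta\cdot\nabla(f(u)G)$, and $f(u)\in W^{1,p}$ near the support of $\eta$ by Lemma \ref{lm:int}. In both cases we conclude by integrating by parts.
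\end{proof}

\section{Blow-up at a zero}\label{app:B}

We prove Proposition \ref{prop:blow}. As in \cite{SoTe}, the tool is a monotonicity formula of Weiss type \cite{We}, which we correct to account for the weight. For a point $x$ of the disc, set
\[
v_t(y)=e^{-\gamma t}u(x+e^ty),\qquad a_t(y)=a(x+e^ty),
\]
so that $-\Delta v_t=a_tf(v_t)$. With $b=2/q-1>0$, define the following functions of $t$:
\[
D=\int_{B_1}|\nabla v_t|^2,\qquad P=\int_{B_1}a_t|v_t|^q,\qquad H=\int_{\partial B_1}v_t^2,\qquad W=D-\frac2qP-\gamma H .
\]

\medskip\noindent\emph{Step 1: monotonicity.}
We have $\partial_tv_t=y\cdot\nabla v_t-\gamma v_t$. Integration by parts gives
\begin{equation}\label{HW}
H'=2(D-P-\gamma H)=2(W+bP),\qquad W'=2\int_{\partial B_1}(\partial_tv_t)^2-\frac2q\int_{B_1}(\partial_ta_t)\,|v_t|^q .
\end{equation}
The last term is at most $2Lb\,e^tP$ in absolute value, where $L=\mathrm{Lip}(a)/(qb\inf a)$. Fix $t_0$ such that $2Le^{t_0}\le1$ and $\overline{B_{e^{t_0}}(x)}$ lies in the disc. From now on $t\le t_0$.

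For $\widetilde W=W+Le^tH$, the identities \eqref{HW} give
\[
\widetilde W'\ge2\int_{\partial B_1}(\partial_tv_t)^2+Le^t(H+2W)\ge2\int_{\partial B_1}(\partial_tv_t)^2+2Le^t\,\widetilde W .
\]
Hence $\mathcal W=e^{-2Le^t}\widetilde W$ and $\mathcal H=e^{2Le^t}H$ satisfy
\begin{equation}\label{mono}
\mathcal W'\ge\frac2e\int_{\partial B_1}(\partial_tv_t)^2,\qquad \mathcal H'=2e^{2Le^t}\big(\widetilde W+bP\big).
\end{equation}
In particular, the limit $\Theta(x)=\lim_{t\to-\infty}\mathcal W(t)\in[-\infty,\infty)$ exists. Being locally an infimum of continuous functions of $x$, it is upper semicontinuous.

\medskip\noindent\emph{Step 2: if $\Theta(x)>-\infty$, then $H$ is bounded.}
Since $|\Delta v_t|\le C(1+|v_t|)$, the local boundedness estimate gives $\mathcal H(t-1)^{q/2}\le C(1+P(t))$. By \eqref{mono},
\[
\mathcal H'(t)\ge-C+c\,\mathcal H(t-1)^{q/2}.
\]
Let $\Gamma$ be large, and suppose that $\mathcal H(s)\ge\Gamma$ for some $s\le t_0-2$. Then $\mathcal H\ge\Gamma-C$ on $[s,s+1]$, and therefore
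\[
\mathcal H(s+2)\ge\mathcal H(s)-2C+c\,(\Gamma-C)^{q/2}\ge\mathcal H(s).
\]
By iteration, $\mathcal H(s)\le\max_{[t_0-2,t_0]}\mathcal H$. This proves the claim.

\medskip\noindent\emph{Step 3: $\Theta<0$ everywhere.}
Suppose that $\Theta(x)\ge0$. Then $\widetilde W\ge0$, so $\mathcal H'\ge2bP\ge0$. By the first identity in \eqref{HW}, we also have $D\le C(\mathcal H'+\mathcal H)$. The trace and Gagliardo-Nirenberg inequalities on $B_1$ give
\[
H\le C\|v_t\|_{L^2}\|v_t\|_{H^1}\le C\|v_t\|_{L^q}^{q/2}\|v_t\|_{H^1}^{2-q/2}\le C\,P^{1/2}(D+H)^{1-q/4}.
\]
Thus $\mathcal H\le C(\mathcal H')^{1/2}(\mathcal H'+\mathcal H)^{1-q/4}$. We distinguish the cases $\mathcal H'\le\mathcal H$ and $\mathcal H'>\mathcal H$, and use that $\mathcal H$ is bounded. This yields
\[
\mathcal H'\ge c\,\mathcal H^\alpha,\qquad \alpha=\max\Big\{\frac q2,\frac4{6-q}\Big\}<1 .
\]
A non-negative solution of this inequality on $(-\infty,t_0]$ vanishes for all sufficiently negative $t$. So $u\equiv0$ near $x$.

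Conversely, $\Theta=0$ on the interior of $\{u=0\}$. Hence the closed set $\{\Theta\ge0\}$ is also open. Since $u\not\equiv0$, it is empty. In the remaining steps we take $x=0$.

\medskip\noindent\emph{Step 4: the case $-\infty<\Theta(0)<0$.}
By Step 2, $v_t$ is bounded in $L^2_\loc(\R^2)$ as $t\to-\infty$. By Schauder estimates, it is precompact in $C^2_\loc(\R^2)$. Every limit $v$ solves $-\Delta v=a(0)f(v)$ and is $\gamma$-homogeneous, by \eqref{mono}. It is nonzero, because the corresponding value of $W$ is $\Theta(0)$.

Therefore $a(0)^{-1/(2-q)}v\in\mathcal U_k$ for some $k>\gamma$. The set of limits is connected and the functions $\psi_k$ have distinct amplitudes, so $k$ does not depend on the limit. The proposition holds with $h(r)=a(0)^{1/(2-q)}r^\gamma$.

\medskip\noindent\emph{Step 5: the case $\Theta(0)=-\infty$.}
Now $W\le\widetilde W\to-\infty$. So eventually $D\le\gamma H+\frac2qP$, while $P\le C(D+H)^{q/2}$. It follows that $D\le C(1+H)$, that $H\to\infty$, and that $P=o(H)$. The frequency
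\[
\mathcal N=\gamma+\frac{H'}{2H}=\frac{D-P}H
\]
thus satisfies $-o(1)\le\mathcal N\le\gamma+o(1)$. In particular, $\log H$ is Lipschitz near $-\infty$.

Consequently, the functions $\hat v_t=v_t/\sqrt{H(t)}$ are bounded in $H^1_\loc(\R^2)$. They solve $-\Delta\hat v_t=H^{(q-2)/2}a_tf(\hat v_t)$, so they are precompact in $C^2_\loc(\R^2)$. Each limit $\hat v$ is harmonic, with $\int_{\partial B_1}\hat v^2=1$. Along the corresponding sequence $t_j$, the functions $\mathcal N(t_j+s)$ converge in $C^1_\loc(\R)$ to
\[
\mathcal N_{\hat v}(s)=\frac{\sum_{n\ge0}n\,c_ne^{2ns}}{\sum_{n\ge0}c_ne^{2ns}},
\]
where $c_n$ is the squared $L^2(\partial B_1)$ norm of the part of $\hat v$ of degree $n$. We have $\mathcal N_{\hat v}'>0$ unless $\hat v$ is homogeneous, in which case $\mathcal N_{\hat v}$ is a constant integer.

Fix a non-integer $\beta$. By compactness, for all sufficiently negative $t$ the equality $\mathcal N(t)=\beta$ implies $\mathcal N'(t)>0$. So $\mathcal N$ takes the value $\beta$ at most once near $-\infty$. As $\beta$ is an arbitrary non-integer, $\mathcal N(t)$ has a limit $k\le\gamma$.

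Every limit $\hat v$ is then a homogeneous harmonic polynomial of degree $k$, and $k\ge1$ because $u(0)=0$. Moreover, $\log H(t)=(2(k-\gamma)+o(1))\,t$. The proposition holds with $h(r)=r^\gamma\sqrt{H(\log r)/\pi}$, since $r^2h(r)^{q-2}=(H/\pi)^{(q-2)/2}\to0$. \qed

\end{document}
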